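\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\title[Continuity of dimension in rank one]{Continuity of dimension for Diophantine approximation in Heisenberg groups and in all rank one spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a non-uniform lattice acting on a real, complex, quaternionic or octonionic hyperbolic space, and let $k(\xi)$ be the Lagrange value of a boundary point $\xi$. We prove that the Hausdorff dimension of $k^{-1}((-\infty,t])$, in the visual metric, is a continuous function of $t$. This extends a theorem of Moreira on the modular group and needs no genericity hypothesis. Up to a countable set, we also determine the levels $t$ at which $k^{-1}(t)$ carries all of this dimension. As an application, the dimension of the set of $\varepsilon$-badly approximable points of a Heisenberg group is continuous in $\varepsilon$.
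\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The classical spectrum}
For an irrational number $\alpha$, put $k(\alpha)=\limsup_{q\to\infty}(q\operatorname{dist}(q\alpha,\mathbb Z))^{-1}$. The finite values of $k$ form the Lagrange spectrum. Write $HD$ for Hausdorff dimension. Moreira \cite{M} proved that
$$t\longmapsto HD(k^{-1}(-\infty,t])$$
is continuous, and that it determines the dimension of the part of the spectrum below $t$. The difficult point is continuity from the left. One has to lower the bound on $k$ strictly while losing little dimension. Moreira cuts and pastes continued fractions at places where an admissible tail lies between two others, so the order of the real line is essential to his argument.

\subsection{Spectra of rank one lattices}
Let $X$ be a rank one symmetric space of non-compact type, scaled so that its largest sectional curvature is $-1$. We give $\partial X$ a visual metric $e^{-(\xi|\xi')_o}$, see \cite{Bou}. From now on $HD$ refers to this metric, and $Q=HD(\partial X)$. For $v\in T^1X$, let $\gamma_v$ be the geodesic of $v$ and $v^\pm=\gamma_v(\pm\infty)$. Let $g_s$ be the geodesic flow and $T=g_1$.

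Let $\Gamma$ be a non-uniform lattice of isometries of $X$. Fix a $\Gamma$-invariant family $\cH$ of horoballs, one at each parabolic fixed point. For $H\in\cH$, let $b_H$ be the Busemann function that vanishes on $\partial H$ and is positive inside $H$. As we recall in Subsection \ref{ss.coord}, there are non-negative functions $u_H^+,u_H^0,u_H^-$ on $T^1X$ with
\begin{equation}\label{e.u}
e^{-2b_H(\gamma_v(s))}=u_H^+(v)e^{2s}+u_H^0(v)+u_H^-(v)e^{-2s}.
\end{equation}
Fix $\theta\in[0,1]$ and define
$$F_H=-\tfrac12\log(u_H^++\theta u_H^0+u_H^-),\qquad f=\max_{H\in\cH}F_H.$$
The \emph{Lagrange value} of $\xi\in\partial X$ is
$$k(\xi)=\limsup_{s\to+\infty}f(g_sv),\qquad\text{where } v^+=\xi.$$
The finite values of $k$ form the \emph{Lagrange spectrum} $\mathcal L$.

The parameter $\theta$ lets us treat the two usual spectra together. For $\theta=1$, $k(\xi)$ is the asymptotic height reached in the cusps by a geodesic ray ending at $\xi$. For $\theta=0$, it measures the approximation of $\xi$ by parabolic points in the Cygan metric (see Section \ref{s.appl}). For the modular group, both give the logarithm of the classical value up to an additive constant. We study the function
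$$D(t)=HD(k^{-1}(-\infty,t]).$$

This geometric theory of approximation was developed by Hersonsky and Paulin \cite{HP1,HP2}. Parkkonen and Paulin proved closedness of such spectra \cite{PP1}, and the existence of Hall rays in dimension at least three \cite{PP2}. The points with finite Lagrange value form a set of full dimension by a theorem of Dani \cite{Dani}; see also \cite{LV} for the Heisenberg group.

Moreira's theorem has been extended to generic conservative horseshoes of surfaces \cite{CMM,LMV} and to generic geodesic flows of surfaces \cite{CMR}. The dimension of the level sets of $k$ is studied in \cite{MV,V}, for the classical spectrum and for surface horseshoes. Unstable leaves are curves in all these works. For simultaneous approximation, where they have higher dimension, the recent papers \cite{Kl,CWZ} establish density of the spectrum and a Hall ray. To our knowledge, continuity of $D$ was not known for any lattice in a complex, quaternionic or octonionic hyperbolic space. There the boundary has no order, and the flow expands at two different rates.

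\subsection{Statement of the main theorems}
Passing to a subgroup of finite index does not change $k$. So we assume that $\Gamma$ is torsion-free, put $M=\Gamma\backslash X$, and consider the compact invariant sets
$$K_t=\{v\in T^1M:\ f(g_sv)\le t\text{ for all }s\in\R\}.$$
We write $h(K_t)$ for the topological entropy of $T$ on $K_t$. The empty set has entropy and dimension $0$.

\begin{theorem}\label{T1}
For all $X,\Gamma,\cH,\theta$ as above, the function $D$ is continuous and $D(\R)=[0,Q)$. Moreover, for every $t\in\R$,
$$D(t)=HD(k^{-1}(-\infty,t))=h(K_t).$$
\end{theorem}

For $\eta\in(0,Q)$ we may therefore put $\eta^-=\min D^{-1}(\eta)$. Let $\mathcal J=\{\eta^-:0<\eta<Q\}$. The next result is the counterpart of \cite[Theorem 1.1]{V}.

\begin{theorem}\label{T2}
In the same setting:
\begin{itemize}
\item $HD(k^{-1}(\eta^-))=\eta$ for every $\eta\in(0,Q)$, and in particular $\mathcal J\subset\mathcal L$;
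\item there is a countable set $\mathcal F$ such that $HD(k^{-1}(t))<D(t)$ whenever $D(t)>0$ and $t\notin\mathcal J\cup\mathcal F$.
\end{itemize}
\end{theorem}

Both theorems rest on the following statement, which takes the place of the order of the line. It says that, under positive entropy, typical orbits do not approach their maximal height exponentially fast.

\begin{theorem}\label{T3}
Let $\mu$ be a $T$-ergodic probability measure on $K_t$ with $h_\mu(T)>0$. For $\mu$-almost every $v$, we have $f(g_sv)<t$ for all $s$, and
$$\lim_{|s|\to\infty}\frac{\log(t-f(g_sv))}{|s|}=0.$$
\end{theorem}

Section \ref{s.appl} gives applications to Heisenberg groups and to geodesics that avoid a ball in a closed manifold. Our results concern subsets of $\partial X$. We do not compute the dimension of $\mathcal L\cap(-\infty,t)$.

\section{Preliminaries}

On $T^1X$ we use the distance $d(v,v')=\max_{0\le s\le1}d_X(\gamma_v(s),\gamma_{v'}(s))$, and on $T^1M$ the quotient distance. In $T^1X$, the function $s\mapsto d(g_sv,g_sv')$ is convex and $d(v,g_sv)=|s|$.

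\subsection{Horospherical coordinates}\label{ss.coord}
We refer to \cite{CDKR} for the following model. The complement of a point $\infty\in\partial X$ is a nilpotent group $N=\R^p\times\R^q$, with $Q=p+2q$. Its law has the form
$$(z,w)(z',w')=(z+z',w+w'+\omega(z,z')),$$
where $\omega$ is bilinear and skew-symmetric. The group has dilations $\delta_\lambda(z,w)=(\lambda z,\lambda^2w)$ and the gauge $\|(z,w)\|=(|z|^4+|w|^2)^{1/4}$. The Cygan metric $\|n^{-1}n'\|$ is locally bi-Lipschitz equivalent to the visual metric.

The space $X$ is $N\times(0,\infty)$, and the curves $s\mapsto(\zeta,e^{-2s})$ are unit speed geodesics from $\infty$ to $\zeta$. A horoball centered at $\infty$ has $b_H(\zeta,a)=\frac12\log a+\mathrm{const}$. If $H$ is centered at $n\in N$, then for some $\rho>0$
\begin{equation}\label{e.bus}
e^{-2b_H(\zeta,a)}=\frac{(a+|z|^2)^2+|w|^2}{\rho a},\qquad (z,w)=n^{-1}\zeta.
\end{equation}
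This gives \eqref{e.u}. For the downward vector at $(\zeta,a)$, the coefficients are
\begin{equation}\label{e.coef}
u_H^+=\frac{\|n^{-1}\zeta\|^4}{\rho a},\qquad u_H^0=\frac{2|z|^2}{\rho},\qquad u_H^-=\frac a\rho .
\end{equation}
If $H$ is centered at $v^-$, then $u_H^0(v)=u_H^-(v)=0$.

In all cases $u_H^0\le2(u_H^+u_H^-)^{1/2}$, and hence
\begin{equation}\label{e.comp}
b_H(\gamma_v(0))\le F_H(v)\le b_H(\gamma_v(0))+\tfrac12\log2.
\end{equation}
The coefficients in \eqref{e.u} are fixed linear combinations of the left side at $s=0,\frac12,1$. It follows that the functions $F_H$ are uniformly Lipschitz. Along the flow they are $1$-Lipschitz. For each $c$, the family of sets $\{b_H\ge c\}$ is locally finite, and the complement of its union is relatively compact modulo $\Gamma$. So $f$ is Lipschitz and has compact sublevel sets in $T^1M$. In particular $k(\xi)$ does not depend on the choice of $v$.

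Finally, the peak value $m_H(v)=\sup_sF_H(g_sv)$ satisfies
\begin{equation}\label{e.peak}
e^{-2m_H}=2(u_H^+u_H^-)^{1/2}+\theta u_H^0 .
\end{equation}

\subsection{Polynomials on the boundary}
Given $v\in T^1X$, choose an isometry that sends $v$ to the downward vector at $(0,1)$. It induces a chart
$$\chi_v:\partial X\setminus\{v^-\}\to N,\qquad \chi_v(v^+)=0.$$
The chart is unique up to an element of $O(p)\times O(q)$, and we may take $\chi_{g_sv}=\delta_{e^s}\circ\chi_v$. If $v'^-=v^-$, the two charts differ by a left translation, a dilation and such an orthogonal map. These range over a compact set when $d(v,v')\le1$.

Give the coordinates of $z$ degree $1$ and those of $w$ degree $2$. Let $\cQ$ be the space of real polynomials on $N$ of degree at most $4$. A subspace of $\cQ$ is \emph{graded} if it is spanned by homogeneous polynomials. Fix an $O(p)\times O(q)$-invariant inner product on $\cQ$ for which different degrees are orthogonal.

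The changes of chart above preserve $\cQ$. So the space of functions $\cQ(v^-)=\{P\circ\chi_v:P\in\cQ\}$ depends only on $v^-$, and the chart $\chi_v$ gives it a norm $\|\cdot\|_v$. Passing from $\chi_v$ to $\chi_{g_sv}$ multiplies the component of degree $j$ by $e^{-js}$. Thus
\begin{equation}\label{e.scale}
\|P\|_{g_sv}\ge e^{-4s}\|P\|_v\qquad(s\ge0).
\end{equation}
There is also a constant $c_0\geq 1$ with the following property. If $v'^-=v^-$, $j\ge0$ and $d(T^iv,T^iv')\le1$ for $0\le i\le j$, then
\begin{equation}\label{e.osc}
\begin{gathered}
\|P\|_{v'}\le c_0\|P\|_v,\qquad |P(v^+)|\le c_0\|P\|_v,\\
|P(v'^+)-P(v^+)|\le c_0e^{-j}\|P\|_v .
\end{gathered}
\end{equation}
For the last inequality, note that $\chi_{T^jv}(v'^+)$ is bounded, so $\|\chi_v(v'^+)\|=O(e^{-j})$.

\subsection{Results on the geodesic flow}\label{ss.facts}
Put $B_n(v,\epsilon)=\{v':d(T^iv,T^iv')\le\epsilon,\ 0\le i\le n\}$. If two orbit segments in a given compact part of $T^1M$ stay close enough to each other, they have lifts that stay equally close. We use this without further mention, together with the following standard results.

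\smallskip
\noindent\textbf{(F1) Visual balls} \cite{Bou}. Each compact subset of $T^1X$ has a constant $C$ such that, for $v,v'$ in it and $n\ge0$:
\begin{itemize}
\item if $d(T^nv,T^nv')\le1$, then $v^+$ and $v'^+$ are at distance at most $Ce^{-n}$;
\item if $v^+$ and $v'^+$ are at distance at most $e^{-n}$, then $d(T^nv,T^nv')\le C$.
\end{itemize}

\noindent\textbf{(F2) Entropy} \cite{Bow,Mis,W}. On a compact invariant set, $T$ is entropy-expansive. So $\mu\mapsto h_\mu(T)$ is upper semicontinuous. If the set is nonempty, some ergodic measure attains its topological entropy.

\smallskip
\noindent\textbf{(F3) Local entropy} \cite{BK}. Let $\mu$ be $T$-ergodic with compact support, $\mu(E)>0$ and $\sigma>0$. There are $\epsilon,n_1>0$ and $E'\subset E$ of positive measure such that
$$\mu(B_n(v,\epsilon))\le e^{-n(h_\mu(T)-\sigma)}\qquad(v\in E',\ n\ge n_1).$$

\noindent\textbf{(F4) Shadowing} \cite{FH}. There are $C_0,r_0,n_0>0$, with $C_0r_0\le1$, having the following property. Let $n\ge n_0$ and $r\le r_0$, and let $(v_j)_{j\in\mathbb Z}$ satisfy $d(g_nv_j,v_{j+1})\le r$. Then there are a vector $y$ and times $s_j$, with $s_0=0$ and $|s_{j+1}-s_j-n|\le C_0r$, such that
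\begin{equation}\label{e.shad}
d(g_{s_j+s}y,g_sv_j)\le C_0r\,e^{-\min\{s,|n-s|\}/2}\qquad(0\le s\le n+1).
\end{equation}
This combines the shadowing lemma with the exponential convergence of nearby geodesic segments in curvature at most $-1$.

\smallskip
\noindent\textbf{(F5) Specification} \cite{CT}. A compact invariant set $Z$ has \emph{weak specification} if, for every $\epsilon>0$, any finite list of orbit segments of $Z$ is $\epsilon$-traced in order by one orbit of $Z$, with gaps bounded in terms of $\epsilon$. An expansive flow with weak specification and positive entropy has a unique measure of maximal entropy. By the lower Gibbs bound, this measure has full support. Hence every proper closed invariant subset of $Z$ has entropy less than $h(Z)$.

\smallskip
\noindent\textbf{(F6) The whole flow.} The vectors with bounded orbit form a set of full dimension in $T^1M$, for a Riemannian metric \cite{Dani}. The Liouville measure is the only flow-invariant probability measure with the maximal entropy $Q$ \cite{OP}.

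\section{Proof of the main theorems}

We first identify dimension with entropy. For Theorem \ref{T3}, we condition $\mu$ on the past and look at the polynomials that vanish on the possible futures. Their common zero set turns out to be unbounded. The futures that graze a horoball satisfy a polynomial equation with bounded zero set, and this prevents $\mu$ from concentrating near them. Theorem \ref{T3} leaves enough room to build horseshoes of strictly smaller height, and Theorems \ref{T1} and \ref{T2} follow.

\subsection{Dimension and entropy}
For $E\subset T^1M$, let $E(\infty)$ be the set of forward endpoints of all lifts of vectors of $E$.

\begin{lemma}\label{l.dim}
\begin{enumerate}
\item If $Z\subset T^1M$ is compact and $T(Z)\subset Z$, then $HD(Z(\infty))\le h(Z)$.
\item If $\mu$ is $T$-ergodic with compact support and $\mu(E)>0$, then $HD(E(\infty))\ge h_\mu(T)$.
\end{enumerate}
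\end{lemma}

\begin{proof}
(1) It suffices to consider the lifts lying in a compact set $W\subset T^1X$. For small $\epsilon$, the set $Z$ is covered by at most $e^{n(h(Z)+o(1))}$ sets $B_n(v,\epsilon)$ with $v\in Z$. Each has boundedly many lifts meeting $W$. By (F1), the endpoints of one lift form a set of diameter $O(e^{-n})$.

(2) Take $E'$ and $\epsilon$ from (F3), and lift $\mu|_{E'}$ to a bounded subset of $T^1X$. Consider the lifted vectors whose endpoints lie in a given set of diameter at most $e^{-n}$. By (F1), they lie in sets of bounded diameter at times $0$ and $n$. Divide them into boundedly many classes of diameter at most $\epsilon$ at both times. By convexity, each class lies in one set $B_n(v,\epsilon)$ with $v\in E'$. Their total mass is therefore $O(e^{-n(h_\mu(T)-\sigma)})$. Apply the mass distribution principle and let $\sigma\to0$.
\end{proof}

Let $K_t^+=\{v:f(g_sv)\le t\text{ for all }s\ge0\}$. Invariant measures on $K_t^+$ are carried by $K_t$, so $h(K_t^+)=h(K_t)$. For $t'<t<t''$ we have
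$$K_{t'}(\infty)\subset k^{-1}(-\infty,t)\subset k^{-1}(-\infty,t]\subset K_{t''}^+(\infty).$$
Lemma \ref{l.dim} and (F2) give
\begin{equation}\label{e.sand}
h(K_{t'})\le HD(k^{-1}(-\infty,t))\le D(t)\le h(K_{t''}).
\end{equation}

\subsection{The polynomial of a horoball}
Fix $t$ and put $\tau=e^{-2t}$. The functions $u_H^+u_H^-$ and $u_H^0$ are invariant under the flow. By \eqref{e.coef}, once $v^-$ is fixed they are polynomials in $v^+$, of degrees at most $4$ and $2$. We may therefore define
$$P_H=4u_H^+u_H^--(\tau-\theta u_H^0)^2\in\cQ(v^-).$$

\begin{lemma}\label{l.poly}
There are $R,c_1>0$, depending only on $t$, with the following property. If $v$ lifts a vector of $K_t$ and $F_H(v)\ge t-4$, then
\begin{enumerate}
\item $0\le P_H(v^+)\le c_1(t-m_H(v))$;
\item $P_H(\xi)\ge1$ whenever $\|\chi_v(\xi)\|=R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S=2(u_H^+u_H^-)^{1/2}$, so that
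\begin{equation}\label{e.fact}
P_H=(S+\theta u_H^0-\tau)(S-\theta u_H^0+\tau).
\end{equation}
The second factor always lies between $\tau$ and $S+\tau$. By \eqref{e.peak}, the first factor at $v^+$ is $e^{-2m_H(v)}-e^{-2t}$. Since $t-4\le m_H(v)\le t$, we have $S(v)\le e^8\tau$, and (1) follows.

The bound $F_H(v)\ge t-4$ gives $u_H^+(v)\le e^8\tau$. The bound $m_H(v)\le t$ gives $2S(v)\ge\tau$. Hence $u_H^-(v)\ge\tau/(16e^8)$. In particular, $H$ is not centered at $v^-$. Let $n$ and $\rho$ be its center and parameter in the coordinates given by $v$. Formula \eqref{e.coef} at $(\zeta,a)=(0,1)$ yields
$$\rho\le16e^8/\tau,\qquad\|n\|^4\le\rho\,u_H^+(v)\le16e^{16}.$$
At a point $\zeta\in N$ we have $S\ge2\|n^{-1}\zeta\|^2/\rho$. So for $R$ large, $S\ge\tau+1/\tau$ on $\{\|\zeta\|=R\}$. Now (2) follows from \eqref{e.fact}.
\end{proof}

\subsection{Conditional measures}
Fix $\mu$ as in Theorem \ref{T3}. Cover $K_t$ by finitely many sets $U=\bigcup_{|s|<r}g_s(B)$, where $B$ is a ball of radius $r$. Let $\cP$ be the partition of $K_t$ that they generate. Its diameter is at most $4r$. We take $r\le1/4$ small enough that close orbits lift as in Subsection \ref{ss.facts} and that $h_\mu(T,\cP)>0$. The latter is possible because $h_\mu(T,\cP)\to h_\mu(T)$ as the diameter tends to zero \cite{W}.

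Let $\cA_j=\bigvee_{i\le j}T^{-i}\cP$, and let $\mu_v^j$ be the conditional measure on the atom $\cA_j(v)$. We identify each atom of $\cA_0$ with one of its lifts. All constructions below are $\Gamma$-equivariant, so the choice does not matter. If $j\ge0$ and $v'\in\cA_j(v)$, then $d(T^iv,T^iv')\le1$ for all $i\le j$. In particular $v'^-=v^-$, and \eqref{e.osc} applies.

We regard $P\in\cQ(v^-)$ as the function $v'\mapsto P(v'^+)$ on the atom, and put
$$I_v=\{P\in\cQ(v^-):P=0\ \ \mu_v^0\text{-almost everywhere}\}.$$
This subspace is the kernel of the quadratic form $\int P^2\,d\mu_v^0$, so it depends measurably on $v$. The use of recurrence in the next proof is familiar from the study of leafwise measures; compare \cite{MT,EK}.

\begin{lemma}\label{l.cone}
For $\mu$-almost every $v$ we have $I_{Tv}=I_v$. Moreover, the elements of $I_v$ have a common zero $\xi$ with $\|\chi_v(\xi)\|=R$.
\end{lemma}

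\begin{proof}
Since $\cP$ is finite, $\mu_v^1$ is a normalized restriction of $\mu_v^0$. Also $T_*\mu_v^1=\mu_{Tv}^0$, and $T$ does not move endpoints. Hence $I_v\subset I_{Tv}$. The two spaces have the same mean dimension, so they are equal almost everywhere. By ergodicity, $\dim I_v$ is almost everywhere constant.

Next we show that $I_v$ is graded in the chart $\chi_v$. Let $\phi(v)$ be its distance, in the Grassmannian of $\cQ$, to the closed set of graded subspaces. In the chart $\chi_{T^jv}$, the space $I_{T^jv}=I_v$ is obtained from its expression in $\chi_v$ by multiplying the components of degree $i$ by $e^{-ij}$. As $j\to\infty$, these subspaces converge to the span of the lowest degree parts of the elements of $I_v$, which is graded. Thus $\phi\circ T^j\to0$ almost everywhere. Since $\mu$ is invariant, $\phi=0$ almost everywhere.

Let $\nu_v$ be the image of $\mu_v^0$ under $v'\mapsto v'^+$. It is a Dirac mass exactly when $I_v$ has codimension one. So this happens almost everywhere or almost nowhere.

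Suppose it happens almost everywhere. Then $\mu_v^0$ is carried by the segment $\{g_sv:|s|\le1\}$. The times that an orbit spends in a set $U$ form a union of intervals of length $2r$. So each $T^{-i}\cP$ cuts this segment at a bounded number of points, and $\bigvee_{i=1}^nT^{-i}\cP$ cuts it into $O(n)$ pieces. Therefore
$$n\,h_\mu(T,\cP)=H_\mu\Big(\bigvee_{i=1}^nT^{-i}\cP\ \Big|\ \cA_0\Big)\le\log n+O(1),$$
which is a contradiction.

Hence the support of $\nu_v$ contains a point $\xi_0\ne v^+$, and all elements of $I_v$ vanish at $\xi_0$. Since $I_v$ is graded, they vanish at $\chi_v^{-1}(\delta_\lambda\chi_v(\xi_0))$ for every $\lambda>0$. Take $\lambda=R/\|\chi_v(\xi_0)\|$.
\end{proof}

Define the seminorms
$$|P|_v=\min_{P'\in I_v}\|P-P'\|_v,\qquad [P]_v=\int|P|_{v'}\,d\mu_v^0(v').$$
The second depends only on $\cA_0(v)$. By \eqref{e.osc}, $c_0^{-1}|P|_v\le[P]_v\le c_0|P|_v$.

Call $H$ \emph{relevant for $v$} if $F_H\ge t-2$ at some point of the lifted element of $\cP$ that contains $v$. The number of relevant horoballs is bounded by a constant $J$. These horoballs and their polynomials depend only on $\cA_0(v)$. By \eqref{e.comp}, each of them satisfies $F_H(v)\ge t-4$.

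\begin{lemma}\label{l.far}
There is $c_2>0$ such that, for almost every $v$, every $H$ relevant for $v$ and every $j\ge0$,
$$[P_H]_{T^jv}\ge c_2e^{-4j}.$$
\end{lemma}

\begin{proof}
Let $\xi$ be the point given by Lemma \ref{l.cone}. By Lemma \ref{l.poly}, $(P_H-P')(\xi)\ge1$ for every $P'\in I_v$. Evaluation at points of gauge $R$ is uniformly bounded on $\cQ$. So $|P_H|_v$ is bounded below by a positive constant. Now use \eqref{e.scale} and $I_{T^jv}=I_v$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
We use a scale by scale argument of the type that gives decay of measures near hyperplanes; compare \cite{DFSU}.

Both $[\cdot]_v$ and the $L^2(\mu_v^0)$ norm are norms on the finite-dimensional space $\cQ(v^-)/I_v$. So for some $\epsilon>0$, the $\cA_0$-measurable set
$$\mathcal G=\big\{v:\ \|P\|_{L^2(\mu_v^0)}\ge\epsilon[P]_v\text{ for all }P\in\cQ(v^-)\big\}$$
has positive measure.

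Subtracting an element of $I_v$ does not change $P$ almost everywhere on the atom. So \eqref{e.osc} gives a constant $c_3$ with two properties. First, $|P|\le c_3[P]_v$ holds $\mu_v^0$-almost everywhere. Second, the essential oscillation of $P$ on each atom of $\cA_\ell$ inside $\cA_0(v)$ is at most $c_3e^{-\ell}[P]_v$. Fix $\ell\ge1$ with $c_3e^{-\ell}\le\epsilon/4$, and put $\beta=\epsilon^2/(2c_3^2)$.

Let $v\in\mathcal G$ and $P\in\cQ(v^-)$. Comparing the $L^2$ and $L^\infty$ bounds, we see that $|P|\ge\frac\epsilon2[P]_v$ on a set of $\mu_v^0$-measure at least $\beta$. By the choice of $\ell$,
\begin{equation}\label{e.trial}
\mu_v^0\big\{v':\ |P|\ge\tfrac\epsilon4[P]_v\ \ \mu_{v'}^\ell\text{-almost everywhere}\big\}\ge\beta .
\end{equation}

Define stopping times for the filtration $(\cA_j)_{j\geq0}$ as follows. Let $j_1(v)$ be the least $j\ge0$ with $T^jv\in\mathcal G$. Let $j_{i+1}(v)$ be the least $j\ge j_i(v)+\ell$ with $T^jv\in\mathcal G$. For $H$ relevant for $v$, say that \emph{trial $i$ succeeds} if
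$$|P_H|\ge\tfrac\epsilon4[P_H]_{T^{j_i}v}\qquad\mu_v^{j_i+\ell}\text{-almost everywhere}.$$
The outcome is determined at time $j_i+\ell\le j_{i+1}$. By \eqref{e.trial} at $T^{j_i}v$, the conditional probability of success given $\cA_{j_i}$ is at least $\beta$.

Let $E_m$ be the set of $v$ for which the first $m$ trials all fail for some relevant $H$. Then
\begin{equation}\label{e.Em}
\mu(E_m)\le J(1-\beta)^m.
\end{equation}
By Lemma \ref{l.far}, almost every $v\notin E_m$ satisfies $|P_H(v^+)|\ge\frac\epsilon4c_2e^{-4j_m(v)}$ for all relevant $H$.

Suppose that $0\le s\le1$ and $f(g_sv)=F_H(g_sv)>t-1$. Then $F_H(v)>t-2$, so $H$ is relevant for $v$. By Lemma \ref{l.poly},
$$t-f(g_sv)\ge t-m_H(v)\ge|P_H(v^+)|/c_1.$$
Hence there is $c_4>0$ such that, for almost every $v\notin E_m$,
\begin{equation}\label{e.slack}
t-f(g_sv)\ge c_4e^{-4j_m(v)}\qquad(0\le s\le1).
\end{equation}
The set $\bigcap_mE_m$ is null and $\mu$ is invariant. So $f<t$ along almost every orbit.

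For $n\in\mathbb Z$ put $m_n=\lceil|n|^{1/2}\rceil$. By \eqref{e.Em} and the Borel--Cantelli lemma, almost every $v$ has $T^nv\notin E_{m_n}$ for all large $|n|$. By the ergodic theorem for $T$ and $T^{-1}$, for each $\sigma\in(0,1)$ the number of $i\in[n,n+\sigma|n|]$ with $T^iv\in\mathcal G$ is asymptotic to $\sigma|n|\mu(\mathcal G)$. This eventually exceeds $\ell m_n$, so $j_{m_n}(T^nv)=o(|n|)$.

Applying \eqref{e.slack} to $T^nv$ gives $t-f(g_sv)\ge e^{-o(|s|)}$. Since $f$ is bounded on $K_t$, the theorem follows. \qed

\subsection{Horseshoes of smaller height}
We now follow Katok's construction of horseshoes \cite{Ka}. Theorem \ref{T3} ensures that the shadowing errors are smaller than the available room.

\begin{proposition}\label{p.lower}
For every $t\in\R$ we have $\sup_{t'<t}h(K_{t'})=h(K_t)$.
\end{proposition}

\begin{proof}
We may assume that $h:=h(K_t)>0$. Let $\mu$ be an ergodic measure on $K_t$ with entropy $h$, and let $\sigma>0$. By Theorem \ref{T3}, there is $\delta>0$ such that
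$$E=\{v:\ f(g_sv)\le t-\delta e^{-|s|/2}\text{ for all }s\in\R\}$$
has positive measure. Take $E'\subset E$ and $\epsilon$ from (F3). Choose $0<r\le r_0$ with
$$\operatorname{Lip}(f)\,C_0r\le\delta/2,\qquad(2C_0+1)r\le\epsilon/2.$$
Then choose $A\subset E'$ of positive measure and diameter at most $r$.

By ergodicity, $\mu(A\cap T^{-n}A)\ge\mu(A)^2/2$ for arbitrarily large $n$. Fix such an $n$, and let $V$ be a maximal $(n,\epsilon)$-separated subset of $A\cap T^{-n}A$. The sets $B_n(v,\epsilon)$ with $v\in V$ cover $A\cap T^{-n}A$, so
$$\#V\ge\tfrac12\mu(A)^2e^{n(h-\sigma)}.$$

Fact (F4) applies to every sequence $(v_j)\in V^{\mathbb Z}$. Let $y$ be the resulting vector. Both $v_j$ and $g_nv_j$ lie in $E$. So for $0\le s\le n+1$, \eqref{e.shad} gives
$$f(g_{s_j+s}y)\le t-\tfrac\delta2e^{-\min\{s,|n-s|\}/2}\le t':=t-\tfrac\delta2e^{-n/4}.$$
The intervals $[s_j,s_j+n+1]$ cover $\R$, so $y\in K_{t'}$.

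It remains to count. Extend each word $(v_0,\dots,v_{L-1})\in V^L$ to a sequence in any way. Sort the words by the integers $\lfloor s_j/r\rfloor$, $0\le j<L$. There are at most $(2C_0+3)^L$ classes.

Suppose that two words in one class differ at the index $j$. Then $d(T^iv_j,T^iv_j')>\epsilon$ for some $0\le i\le n$, and the corresponding vectors satisfy
$$d(g_{s_j+i}y,g_{s_j+i}y')>\epsilon-(2C_0+1)r\ge\epsilon/2.$$
So each class gives a subset of $K_{t'}$ that is $\epsilon/2$-separated by the flow within time $L(n+1)$. Letting $L\to\infty$, we obtain
$$h(K_{t'})\ge\frac{\log\#V-\log(2C_0+3)}{n+1}.$$
This exceeds $h-2\sigma$ when $n$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
The non-decreasing function $t\mapsto h(K_t)$ is left continuous by Proposition \ref{p.lower}. Let $t_j\downarrow t$, and suppose that all the sets $K_{t_j}$ are nonempty, since otherwise there is nothing to prove. Any limit of measures of maximal entropy of the $K_{t_j}$ is carried by $\bigcap_jK_{t_j}=K_t$. So right continuity follows from (F2). Now \eqref{e.sand} gives the stated equalities and the continuity of $D$.

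It remains to find the range. Since $f$ is bounded below, $D(t)=0$ for very negative $t$. If $h(K_t)=Q$, we could average a measure of maximal entropy on $K_t$ over $g_s$, $0\le s\le1$. This would give a compactly supported flow-invariant measure of entropy $Q$, contrary to (F6). So $D<Q$.

By (F6), the set $\{k<\infty\}$ has Euclidean Hausdorff dimension $p+q$. In a bounded part of $N$, a Cygan ball of radius $r<1$ is covered by $O(r^{-p})$ Euclidean balls of radius $r^2$. Hence
$$2(p+q)\le HD(\{k<\infty\})+p.$$
This says that $\sup_tD(t)\ge Q$, and so $D(\R)=[0,Q)$. \qed

\subsection{Proof of Theorem \ref{T2}}
Let $\mu$ be an ergodic measure of entropy $\eta$ on $K_{\eta^-}$. The invariant function $v\mapsto k(v^+)$ is almost everywhere equal to a constant $t\le\eta^-$. Lemma \ref{l.dim} gives
$$\eta\le HD(k^{-1}(t))\le D(t)\le\eta.$$
By the definition of $\eta^-$, we get $t=\eta^-$. This proves the first assertion.

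For the second, we split an approximation of finite type into transitive pieces, as in \cite{V}. If $D(t)=\eta>0$ and $t\notin\mathcal J$, then $D^{-1}(\eta)$ is a non-degenerate interval. There are countably many such intervals. So it suffices to fix $t_1<t_2$ in $D^{-1}(\eta)$ and to prove that $HD(k^{-1}(t))<\eta$ for all but finitely many $t<t_1$.

Fix $n\ge n_0$ and a small $r>0$. Choose a finite set $V\subset K_{t_1}^+$ such that every orbit segment of length $n$ in $K_{t_1}^+$ stays $r/2$-close to the segment of some element of $V$. Draw an arrow $v\to v'$ between elements of $V$ when $d(g_nv,v')\le r$.

For each strongly connected component that contains an arrow, let $Z_i$ be the union of all orbits that shadow, in the sense of (F4), a bi-infinite path in that component. The space of paths is compact and the conditions in (F4) are closed. So $Z_i$ is compact and invariant. For small $r$ it lies in $K_{t_2}$, and hence $h(Z_i)\le\eta$.

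A forward orbit in $K_{t_1}^+$ determines a path, which eventually stays in one component. Extend its tail backwards inside that component and apply (F4). The resulting orbit has a lift that remains at bounded distance from the original ray. Therefore
\begin{equation}\label{e.cover}
k^{-1}(-\infty,t_1)\subset\bigcup_iZ_i(\infty).
\end{equation}

Each $Z_i$ has weak specification. Indeed, given orbit segments in $Z_i$, take the paths that they shadow, keeping $m$ extra arrows at both ends. Join these paths by paths of bounded length in the component, extend to a bi-infinite path, and apply (F4). The new orbit lies in $Z_i$ and follows each prolonged segment at bounded distance in $X$. If $m$ is large in terms of $\epsilon$, negative curvature makes it $\epsilon$-close to each original segment after a shift of time. The gaps are bounded in terms of $m$.

Let $t<t_1$ be different from the finitely many numbers $\max_{Z_i}f$. If $t>\max_{Z_i}f$, then $Z_i(\infty)$ does not meet $k^{-1}(t)$. Otherwise choose $t'$ with $t<t'<\max_{Z_i}f$. Then
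$$k^{-1}(t)\cap Z_i(\infty)\subset(Z_i\cap K_{t'}^+)(\infty).$$
By Lemma \ref{l.dim}, this set has dimension at most $h(Z_i\cap K_{t'})$. The set $Z_i\cap K_{t'}$ is a proper closed invariant subset of $Z_i$. Its entropy is less than $\eta$, by (F5) if $h(Z_i)>0$ and trivially otherwise. Together with \eqref{e.cover}, this gives $HD(k^{-1}(t))<\eta$. \qed

\section{The main theorems for Heisenberg groups and for balls}\label{s.appl}

\subsection{Heisenberg groups}
Let $m\ge1$, and let $\mathcal O$ be the ring of integers of an imaginary quadratic field. On $\C\times\C^m\times\C$ consider the Hermitian form
$$\langle x,y\rangle=x_0\bar y_2+x_2\bar y_0-2x_1\cdot\bar y_1.$$
To a point $\xi=(z,w)$ of the Heisenberg group $N=\C^m\times\R$ we attach the null vector $\hat\xi=(1,z,|z|^2+iw)$. The Cygan metric is $d_N(\xi,\xi')=|\langle\hat\xi,\hat\xi'\rangle|^{1/2}$.

A point $r\in N$ is \emph{rational} if $\lambda\hat r\in\mathcal O^{m+2}$ for some $\lambda\ne0$. Let $q(r)$ be the least modulus of such a $\lambda$. For $\xi$ not rational, put
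$$c(\xi)=\liminf_r\,q(r)\,d_N(\xi,r),$$
where $r$ leaves every finite set of rational points. Up to normalization, this is the approximation constant of \cite{HP2,LV}. Let
$$\Delta(\varepsilon)=HD\{\xi:c(\xi)\ge\varepsilon\},\qquad\varepsilon>0.$$

\begin{theorem}\label{T4}
The function $\Delta$ is continuous, with image $[0,2m+2)$. For $0<\eta<2m+2$, let $\varepsilon_\eta=\max\Delta^{-1}(\eta)$. Then
$$HD\{\xi:c(\xi)=\varepsilon_\eta\}=\eta.$$
For all but countably many other $\varepsilon$ with $\Delta(\varepsilon)>0$, the set $\{c=\varepsilon\}$ has dimension less than $\Delta(\varepsilon)$.
\end{theorem}

\begin{proof}
Let $X$ be the complex hyperbolic space of positive lines of the form, so that $Q=2m+2$. The point with coordinates $(z,w,a)$ is the line spanned by $y=(1,z,|z|^2+a+iw)$, and $\langle y,y\rangle=2a$. The unitary group of the form over $\mathcal O$ acts as a non-uniform lattice. Its parabolic fixed points are the null lines that meet $\mathcal O^{m+2}\setminus\{0\}$ \cite{Bor}.

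On each such line take a shortest nonzero vector $x\in\mathcal O^{m+2}$, and define a horoball by
$$e^{-2b_H(y)}=2|\langle y,x\rangle|^2/\langle y,y\rangle.$$
This family is invariant. The horoball at a rational point $r$ satisfies \eqref{e.bus} with $\rho=q(r)^{-2}$.

Take $\theta=0$ and the vertical geodesic ending at a non-rational point $\xi$. By \eqref{e.coef} and \eqref{e.peak}, the horoball at $r$ has
$$e^{-2m_H}=2q(r)^2d_N(\xi,r)^2,$$
and the peak occurs at $a=d_N(\xi,r)^2$. Since $q(r)\ge1$, the peaks above a given level occur at times bounded from below. By local finiteness, only finitely many of them occur in a bounded time interval. Also, each $F_H$ tends to $-\infty$ along the geodesic. Hence $k(\xi)=\limsup_Hm_H$, that is,
$$c(\xi)=e^{-k(\xi)}/\sqrt2.$$
The result now follows from Theorems \ref{T1} and \ref{T2}.
\end{proof}

\subsection{Geodesics that avoid a ball}

\begin{theorem}\label{T5}
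Let $\Gamma$ be a cocompact lattice of isometries of $X$, and let $o\in X$. For $\xi\in\partial X$, let $\gamma_\xi$ be a geodesic ray ending at $\xi$. Then
$$r\longmapsto HD\big\{\xi:\ \liminf_{s\to\infty}d_X(\gamma_\xi(s),\Gamma o)\ge r\big\}$$
is continuous on $[0,\infty)$.
\end{theorem}

\begin{proof}
Take $\cH=\Gamma o$, $b_H=-\log\cosh d_X(\cdot,H)$ and $\theta=1$, and pass to a torsion-free subgroup of finite index. The set in the statement is $k^{-1}(-\infty,-\log\cosh r]$. For $H=(n,a_0)$, the distance formula in horospherical coordinates \cite{ADY} reads
$$e^{-2b_H(\zeta,a)}=\frac{(a+a_0+|z|^2)^2+|w|^2}{4a_0a},\qquad(z,w)=n^{-1}\zeta.$$
So \eqref{e.u} holds with $\rho=4a_0$ and
$$u_H^+=\frac{(a_0+|z|^2)^2+|w|^2}{\rho a},\qquad u_H^0=\frac{2(a_0+|z|^2)}\rho,\qquad u_H^-=\frac a\rho.$$

The proof of Lemma \ref{l.poly} used only the following features of \eqref{e.coef}:
\begin{itemize}
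\item $u_H^+u_H^-$ and $u_H^0$ are polynomials of degrees at most $4$ and $2$;
\item $u_H^0\le2(u_H^+u_H^-)^{1/2}$;
\item $u_H^-=a/\rho$ and $u_H^+\ge\|n^{-1}\zeta\|^4/(\rho a)$.
\end{itemize}
All three remain true. Moreover, each $b_H$ is $1$-Lipschitz, the sets $\{b_H\ge c\}$ form a locally finite family, and $T^1M$ is compact. So the proofs of Theorem \ref{T3}, of Proposition \ref{p.lower} and of the continuity of $D$ apply unchanged.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADY} J.-P. Anker, E. Damek and C. Yacoub, \emph{Spherical analysis on harmonic $AN$ groups}, Ann. Scuola Norm. Sup. Pisa 23 (1996), 643--679.

\bibitem{Bor} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{Bou} M. Bourdon, \emph{Structure conforme au bord et flot g\'eod\'esique d'un CAT$(-1)$-espace}, Enseign. Math. 41 (1995), 63--102.

\bibitem{Bow} R. Bowen, \emph{Entropy-expansive maps}, Trans. Amer. Math. Soc. 164 (1972), 323--331.

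\bibitem{BK} M. Brin and A. Katok, \emph{On local entropy}, Lecture Notes in Math. 1007, Springer, 1983, 30--38.

\bibitem{CMM} A. Cerqueira, C. Matheus and C. G. Moreira, \emph{Continuity of Hausdorff dimension across generic dynamical Lagrange and Markov spectra}, J. Mod. Dyn. 12 (2018), 151--174.

\bibitem{CMR} A. Cerqueira, C. G. Moreira and S. Roma\~na, \emph{Continuity of Hausdorff dimension across generic dynamical Lagrange and Markov spectra II}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{CWZ} Y. Cheung, Z. W. Wang and R. Zhang, \emph{Existence of a Hall ray in two-dimensional Lagrange spectra}, arXiv:2609.23464.

\bibitem{CT} V. Climenhaga and D. J. Thompson, \emph{Unique equilibrium states for flows and homeomorphisms with non-uniform structure}, Adv. Math. 303 (2016), 745--799.

\bibitem{CDKR} M. Cowling, A. Dooley, A. Kor\'anyi and F. Ricci, \emph{An approach to symmetric spaces of rank one via groups of Heisenberg type}, J. Geom. Anal. 8 (1998), 199--237.

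\bibitem{Dani} S. G. Dani, \emph{Bounded orbits of flows on homogeneous spaces}, Comment. Math. Helv. 61 (1986), 636--660.

\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{Extremality and dynamically defined measures, part I}, Selecta Math. 24 (2018).

\bibitem{EK} M. Einsiedler and A. Katok, \emph{Rigidity of measures: the high entropy case and non-commuting foliations}, Israel J. Math. 148 (2005), 169--238.

\bibitem{FH} T. Fisher and B. Hasselblatt, \emph{Hyperbolic flows}, European Mathematical Society, 2019.

\bibitem{HP1} S. Hersonsky and F. Paulin, \emph{Diophantine approximation for negatively curved manifolds}, Math. Z. 241 (2002), 181--226.

\bibitem{HP2} S. Hersonsky and F. Paulin, \emph{Diophantine approximation in negatively curved manifolds and in the Heisenberg group}, in Rigidity in dynamics and geometry, Springer, 2002, 203--226.

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

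\bibitem{Kl} D. Kleinbock, \emph{Density of the multidimensional Lagrange spectrum}, arXiv:2608.30735.

\bibitem{LV} A. Lukyanenko and J. Vandehey, \emph{Intrinsic Diophantine approximation in Carnot groups and in the Siegel model of the Heisenberg group}, Monatsh. Math. 192 (2020).

\bibitem{MT} G. A. Margulis and G. M. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994), 347--392.

\bibitem{Mis} M. Misiurewicz, \emph{Topological conditional entropy}, Studia Math. 55 (1976), 175--200.

\bibitem{M} C. G. Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. 188 (2018), 145--170.

\bibitem{MV} C. G. Moreira and C. Villamil, \emph{Concentration of dimension in extremal points of left-half lines in the Lagrange spectrum}, arXiv:2309.14646.

\bibitem{LMV} C. G. Moreira, C. Villamil and D. Lima, \emph{Continuity of fractal dimensions in conservative generic Markov and Lagrange dynamical spectra}, arXiv:2305.07819.

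\bibitem{OP} J.-P. Otal and M. Peign\'e, \emph{Principe variationnel et groupes kleiniens}, Duke Math. J. 125 (2004), 15--44.

\bibitem{PP1} J. Parkkonen and F. Paulin, \emph{On the closedness of approximation spectra}, J. Th\'eor. Nombres Bordeaux 21 (2009).

\bibitem{PP2} J. Parkkonen and F. Paulin, \emph{Prescribing the behaviour of geodesics in negative curvature}, Geom. Topol. 14 (2010), 277--392.

\bibitem{V} C. C. Silva Villamil, \emph{Concentration of dimension in the Lagrange spectrum}, arXiv preprint, November 2024.

\bibitem{W} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\end{thebibliography}
\end{document}
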